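\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\J}{\mathcal J}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nm}{\mathrm n_-}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Morse inequalities for periodic geodesics]{On the Morse inequalities for periodic Lorentzian geodesics and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Lorentzian manifold carries a periodic geodesic whenever each of its inextendible null geodesics has a pair of conjugate points. If the manifold is time orientable, then, apart from one case in which the fundamental group is virtually $\Z$, the spacelike periodic geodesics, graded by their spectral flow, satisfy the Morse inequalities of the free loop space. This gives Lorentzian versions of the theorems of Cartan, Lyusternik--Fet and Gromoll--Meyer that require no Killing field. In arbitrary signature we obtain the same conclusions for almost every member of a monotone family of metrics admitting suitable families of timelike tori.
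\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical existence theorems for closed Riemannian geodesics come from Morse theory on the free loop space $\Lambda M$. There is a closed geodesic in every nontrivial free homotopy class (Cartan), there is one on every closed manifold (Lyusternik--Fet), and there are infinitely many when $M$ is simply connected and the Betti numbers of $\Lambda M$ are unbounded (Gromoll--Meyer \cite{GM}). For an indefinite metric the energy is unbounded in both directions, its critical points have infinite index, and the Palais--Smale condition can fail. With a future Morse theory in view, Benevieri and Piccione \cite{BP} introduced the \emph{spectral flow} of a periodic geodesic as a replacement for the index, and Javaloyes and Piccione \cite{JP} studied it under iteration. A global theory was developed by Biliotti, Mercuri and Piccione \cite{BMP} for globally hyperbolic spacetimes with a timelike Killing field. For geodesics with fixed endpoints see \cite{AM}.

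On a closed Lorentzian manifold even the existence of one periodic geodesic is delicate. It is known under causality assumptions that allow one to maximize length \cite{Ga,Ti}, in the presence of a suitable Killing field \cite{FJP,Sa}, for surfaces \cite{Su}, and for locally symmetric spaces \cite{Al}. Some hypothesis is necessary: Allout, Belkacem and Zeghib \cite{ABZ} found closed Lorentzian manifolds with no periodic geodesic. Their examples are incomplete. Allout and Chaib constructed a complete example of signature $(2,4)$, and asked whether every complete closed Lorentzian manifold has a periodic geodesic \cite[Problem~1.2]{AC}.

The purpose of this paper is to carry out the Morse theory on closed Lorentzian manifolds under the following assumption.
\begin{itemize}
\item[(N)] \emph{Every inextendible null geodesic has a pair of conjugate points.}
\end{itemize}
This condition is open and conformally invariant. It follows from null completeness together with the null energy and genericity conditions of the singularity theorems, and every closed manifold with a contact form carries metrics that satisfy it (Example~\ref{ex:contact}).

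We prove that \emph{condition {\rm(N)} forces the existence of a periodic geodesic} (Corollary~\ref{cor:exist}). More precisely, for time orientable $M$ we obtain an alternative (Theorem~\ref{thm:main}). In the first case the universal covering has a compact Cauchy hypersurface, $\pi_1(M)$ is virtually $\Z$, and Tipler's theorem \cite{Ti} provides a timelike periodic geodesic. In the second case the spacelike periodic geodesics satisfy the Morse inequalities of the pair $(\Lambda M,M)$, with degrees shifted by one, and the three classical theorems hold for them. No nondegeneracy assumption is needed. In particular, the question of \cite{AC} has a positive answer under the null energy and genericity conditions. We do not settle it in general.

Two difficulties have to be overcome. The first is to obtain finite minimax values. A cycle in $\Lambda M$ must be thickened in all timelike directions without letting the energy go to $+\infty$, and a timelike flow usually stretches curves too much for this. We use instead a closed timelike curve through each point, depending smoothly on the point; we call such a family a \emph{clock}. Null conjugate points make long timelike curves flexible enough to construct one. The thickened cycles are then detected by intersecting them with the loops tangent to a spacelike distribution, in the spirit of the linking arguments of \cite{BR}. Clocks are analogous to the positive loops of contactomorphisms that produce closed Reeb orbits in \cite{AFM}.

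The second difficulty is compactness. Under (N), a fast geodesic of bounded energy is almost null along most of its length, and therefore has large index. As in the penalization method of Benci and Giannoni \cite{BG}, the critical points created by a cutoff then do not contribute in the degree under consideration. Without (N), Struwe's monotonicity argument \cite{St} can take the place of this estimate, and it gives a result for almost every metric in any signature (Theorem~\ref{thm:ae}).

Section~\ref{sec:prelim} collects the facts that we need about the index and about broken geodesics. Clocks are constructed in Section~\ref{sec:clocks} and used in Section~\ref{sec:cycles} to produce cycles. The Morse inequalities are proved in Section~\ref{sec:morse}, and their geometric consequences are drawn in Section~\ref{sec:appl}. Two finite dimensional lemmas are deferred to the Appendix.

\section{Preliminaries. The index of a periodic geodesic}\label{sec:prelim}

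Throughout, $M$ is a closed connected manifold of dimension $n$ and $g$ is a smooth semi-Riemannian metric of index $q\ge1$. Norms, lengths, distances and Lipschitz constants refer to an auxiliary Riemannian metric $h$. A \emph{periodic geodesic} is a nonconstant geodesic $\gamma:\R/\Z\to M$, considered up to translation of the parameter. It is spacelike if $g(\dot\gamma,\dot\gamma)>0$. Two of them are \emph{geometrically distinct} if their images differ. Homology has coefficients in a field $\K$, and $M\subset\Lambda M$ is the set of constant loops.

By the geodesic equation there is a constant $C$ such that, along every nonconstant geodesic,
\begin{equation}\label{eq:speed}
\log|\dot\gamma|\ \text{ is a $C$-Lipschitz function of arc length.}
\end{equation}
In particular, inextendible geodesics have infinite length in both directions.

Fix $\rho>0$, smaller than the injectivity radius of $h$, and call a geodesic arc \emph{short} if its length is less than $2\rho$. We take $\rho$ so small that short arcs contain no conjugate pair, and that points at distance less than $\rho$ are joined by a unique short arc, depending smoothly on them.

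\subsection{Broken Jacobi fields}
Let $I$ be the index form of a geodesic $\gamma$, and denote by $\nm$ the index of a symmetric form. Divide $\gamma$ into $N$ short arcs. A \emph{broken Jacobi field} is a continuous field that is a Jacobi field on each arc; it is determined by its values at the vertices. If $\gamma$ is a segment, let $\J_0$ be the space of those that vanish at both ends. If $\gamma$ is periodic, let $\J$ be the space of periodic ones. In the respective cases we set
\[
\mu_0(\gamma)=\nm(I|_{\J_0})-q(N-1),\qquad \mu(\gamma)=\nm(I|_{\J})-q(N-1).
\]
These integers are lower semicontinuous in the geodesic and in the metric. The kernel of $I|_\J$ consists of the periodic Jacobi fields. Its dimension $\nu(\gamma)$ lies between $1$ and $2n$, and $\gamma$ is \emph{nondegenerate} if $\nu(\gamma)=1$.

\begin{lem}\label{lem:index}
The following statements hold.
\begin{enumerate}
\item The integers $\mu_0$ and $\mu$ do not depend on the subdivision.
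\item If a periodic geodesic $\gamma$ is cut into segments $\gamma_1,\dots,\gamma_r$, then $\mu(\gamma)\ge\sum_j\mu_0(\gamma_j)-q(r-1)$.
\item There is $\alpha\in\R$ such that the iterates of $\gamma$ satisfy $\mu(\gamma^m)=m\alpha+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
A new vertex $t$ in an arc $[a,b]$ adds an $I$-orthogonal summand, formed by the broken Jacobi fields supported in $[a,b]$. Identify it with $T_{\gamma(t)}M$. On it $I$ is nondegenerate for every $t$, because $a$ and $b$ are not conjugate, and $I$ is asymptotic to $g/(t-a)$ as $t\to a$. Its index is therefore $q$, which proves (1). For (2), restrict $I$ to the fields vanishing at the cuts.

For (3) we use Bott's argument \cite{Bo}; compare \cite{JP}. The complexification of the space $\J$ of $\gamma^m$ is the orthogonal sum, over $\omega^m=1$, of the spaces of broken Jacobi fields along $\gamma$ with $V(t+1)=\omega V(t)$. On such a space $I$ is a Hermitian matrix of order $nN$ whose entries are Laurent polynomials in $\omega$. Its index is thus a step function on the unit circle, and the sum of this function over the $m$-th roots of unity differs from $m$ times its mean by a bounded amount.
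\end{proof}

\begin{rem}
If $\gamma$ has a periodic orthonormal frame, then $\mu(\gamma)=-\mathfrak{sf}(\gamma)$, where $\mathfrak{sf}(\gamma)$ is the spectral flow of \cite{BP}. Indeed, $\mathfrak{sf}(\gamma)$ is the spectral flow of a path of forms $B_t$ from $B_0(V,W)=\int G(V',W')$, with $G$ constant of index $q$, to $B_1=I$. For large $N$, every $B_t$ is nondegenerate on the space of fields vanishing at the points $i/N$. The restriction formula \cite[Theorem~4.4]{BP}, applied to this space, gives $\mathfrak{sf}(\gamma)=q(N-1)-\nm(I|_\J)$.
\end{rem}

\begin{lem}\label{lem:null}
Let $q=1$. For a null geodesic segment $\gamma$, let $\J^\perp\subset\J_0$ consist of the fields that are everywhere orthogonal to $\dot\gamma$. Then $\mu_0(\gamma)=\nm(I|_{\J^\perp})$. If {\rm(N)} holds, then for every $j$ there is $L$ such that $\mu_0(\gamma)\ge j$ for all null geodesic segments of length at least $L$.
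\end{lem}

\begin{proof}
The fields in $\J_0$ tangent to $\gamma$ form an isotropic subspace of dimension $N-1$. Its $I$-orthogonal is $\J^\perp$, which has codimension $N-1$. Hence $\nm(I|_{\J_0})=\nm(I|_{\J^\perp})+N-1$.

The form $I$ is nonnegative on fields orthogonal to $\dot\gamma$ that vanish at all vertices. So $\mu_0(\gamma)$ is also the index of $I$ on all fields orthogonal to $\dot\gamma$ that vanish at the ends. It follows that, on null geodesics, $\mu_0$ is nonnegative and superadditive under concatenation. It is positive if the interior of $\gamma$ contains a conjugate pair \cite[Chapter~10]{BEE}. Under (N), every null direction is thus tangent, at the midpoint, to a segment with $\mu_0\ge1$. By semicontinuity and compactness one length serves for all null directions, and superadditivity concludes the proof.
\end{proof}

\subsection{Polygons}
For $\dist(x,y)<\rho$, put $\sigma(x,y)=g(\dot c,\dot c)$, where $c:[0,1]\to M$ is the short arc from $x$ to $y$. If $y=\exp^h_xv$, then
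\begin{equation}\label{eq:sigma}
\sigma(x,y)=g(v,v)+O(|v|^3).
\end{equation}
Let $D_N$ be the manifold of \emph{polygons} $z=(z_i)_{i\in\Z/N}$ with $\dist(z_i,z_{i+1})<\rho$, and set
\[
E(z)=N\sum_i\sigma(z_i,z_{i+1}),\qquad Q(z)=N\sum_i\dist(z_i,z_{i+1})^2.
\]
The set $\{Q\le K\}$ is compact when $K<N\rho^2$. \emph{Whenever $N$ is taken large, it runs through the factorials}, so that it is divisible by any prescribed integer.

The nonconstant critical points of $E$ are the polygons $z_i=\gamma(\tau+i/N)$ that divide a periodic geodesic $\gamma$ into short arcs. There $E=g(\dot\gamma,\dot\gamma)$ and $Q\le\int|\dot\gamma|^2$. The Hessian of $E$ is $2I|_\J$, so that
\begin{equation}\label{eq:hess}
\text{index}=\mu(\gamma)+q(N-1),\qquad\text{nullity}=\nu(\gamma).
\end{equation}
For large $N$, a given $\gamma$ yields a critical circle $\Gamma_N(\gamma)$. We call $\gamma$ \emph{isolated} if it is not a $C^1$ limit of other periodic geodesics. For an isolated critical circle $\Gamma$ of a function $f$ at level $c$, write $C_*(\Gamma)=H_*(\{f<c\}\cup\Gamma,\{f<c\})$. These local homology groups are finite dimensional. For isolated $\gamma$ we define
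\[
\beta(\gamma)=\limsup_{N\to\infty}\ \max_j\ \dim C_j\big(\Gamma_N(\gamma)\big).
\]
The next lemma adapts the local argument of Gromoll and Meyer \cite{GM0,GM}.

\begin{lem}\label{lem:beta}
If $\gamma$ is nondegenerate, then it is isolated and $\beta(\gamma)\le1$. If all iterates of $\gamma$ are isolated, then $\sup_m\beta(\gamma^m)<\infty$.
\end{lem}

\begin{proof}
The first statement follows from the Morse--Bott lemma. For the second, we allow as coefficients both $\K$ and the local system with monodromy $-1$ around the circle. Suppose that a submanifold $Y\supset\Gamma$ has, near $\Gamma$, a tubular neighborhood on whose fibers the points of $Y$ are nondegenerate critical points of $f$. By the Morse lemma with parameters and the Thom isomorphism, $f$ and $f|_Y$ have the same local homology at $\Gamma$, up to a shift of degree and a possible exchange of the two coefficient systems. We apply this reduction twice.

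Let $e$ be a common multiple of the orders of those eigenvalues of the monodromy of the Jacobi equation along $\gamma$ that are roots of unity. Put $l=\gcd(m,e)$. Every periodic Jacobi field along $\gamma^m$ is then an iterate of one along $\gamma^l$. Fix $N_0$ such that $\Gamma_{N_0}(\gamma)$ is defined, let $N$ be a multiple of $mN_0$, and set $N'=Nl/m$.

First let $Y\cong D_{N'}$ be the fixed set of the cyclic shift of $D_N$ by $N'$ vertices, with an invariant tubular neighborhood. Its points are fiberwise critical by symmetry. They are fiberwise nondegenerate near $\Gamma_N(\gamma^m)$, because the kernel of the Hessian is tangent to $Y$. Moreover $E|_Y$ is a positive multiple of the function $E$ of $D_{N'}$, so we are reduced to $\Gamma_{N'}(\gamma^l)$.

Next let $Y\subset D_{N'}$ consist of the polygons obtained by evenly subdividing the short arcs of a polygon with $lN_0$ vertices, the fibers being defined by fixing these vertices. Fiberwise nondegeneracy holds since short arcs have no conjugate pair. We are reduced to $\Gamma_{lN_0}(\gamma^l)$, and there are only finitely many values of $l$.
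\end{proof}

\section{Families of closed timelike curves}\label{sec:clocks}

\begin{defin}
A \emph{clock} for $g$ is a smooth map $\Phi:M\times(\R^q/\Z^q)\to M$ such that $\Phi(x,0)=x$ and $g(\partial_t\Phi\,u,\partial_t\Phi\,u)<0$ at every point $(x,t)$, for all $u\in\R^q\setminus\{0\}$. It is \emph{contractible} if it is homotopic to the projection onto $M$. The metric $g$ is \emph{admissible} if it has a contractible clock, or if it has a clock and $\pi_1(M)$ is finite.
\end{defin}

The maps $\Phi(\cdot,t)$ need not be diffeomorphisms. A clock for $g$ is also a clock for all nearby metrics.

In the rest of this section $g$ is Lorentzian and time oriented, and satisfies (N). Let $X$ be a future timelike field with $g(X,X)=-1$, let $\varphi_t$ be its flow, and set $\theta=-g(X,\cdot)$ and $h=g+2\theta^2$. The \emph{duration} of a future causal curve is the integral of $\theta$ along it; it does not exceed the length.

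A \emph{timelike family} over a compact space $P$ is a continuous family of Lipschitz paths $c_p:[0,1]\to M$, $p\in P$, whose velocities lie almost everywhere in one compact set of future timelike vectors. When such paths are cut or concatenated, we reparametrize them proportionally to duration. A \emph{timelike homotopy} is a timelike family over $P\times[0,1]$ whose endpoints do not depend on the second variable.

\subsection{Moving the endpoints}
The constant $\eta$ in the following lemma does not depend on how close the given paths are to being null.

\begin{lem}\label{lem:move}
For every compact manifold $P$, possibly with corners, there are $L,\eta>0$ with the following property. Let $c$ be a timelike family over $P$ whose paths have duration at least $L$, and let $e:P\to M$ be continuous, with $\dist(e(p),c_p(1))\le\eta$. Then one can change the final arcs of duration $L$ so as to obtain a timelike family $c'$ with $c_p'(0)=c_p(0)$ and $c'_p(1)=e(p)$.

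The family $c'$ is homotopic, with fixed endpoints, to $c$ followed by the minimal $h$-geodesics to $e(p)$. Over the set $P_0=\{p:e(p)=c_p(1)\}$ there is a timelike homotopy from $c$ to $c'$ that changes only the final arcs.
\end{lem}

\begin{proof}
Take $L$ from Lemma~\ref{lem:null} with $j=\dim P+1$. Take $m$ so large that causal arcs of duration $L/m$ have length less than $\rho$ and lie in small convex neighborhoods. Let $\mathcal C\subset M^{m+1}$ be the set of chains $z=(z_0,\dots,z_m)$ that divide a future causal curve of duration $L$ into arcs of equal duration. It is compact, because a uniform limit of such curves is again one. On a small neighborhood $\mathcal O$ of $\mathcal C$ put
\[
\sigma_i(z)=\sigma(z_{i-1},z_i),\qquad F=\max_{1\le i\le m}\sigma_i.
\]
Then $F\le0$ on $\mathcal C$, and chains in $\mathcal O$ with $F<0$ define future timelike broken geodesics.

\smallskip
\emph{Claim. Each $z^\circ\in\mathcal C$ has a neighborhood $U$ and a number $\delta^\circ>0$ such that for every small $r>0$ there is $\delta>0$ with the following property. Given $\varepsilon>0$, any continuous map $z:P\to\mathcal O$ can be deformed in $\mathcal O$, keeping $z_0,z_m$ fixed and moving each chain by at most $r$, so that $F\le\max\{F(z)+\varepsilon,-\delta^\circ\}$ during the deformation, and $F\le\max\{F(z)-\delta,-\delta^\circ\}$ at its end wherever $z\in U$.}
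\smallskip

Let $\chi$ be a cutoff function with small support, equal to $1$ near the closure of a neighborhood $U$ of $z^\circ$. Suppose first that some variation $Y$ of the interior vertices satisfies $d\sigma_i(Y)<0$ for all $i$ with $\sigma_i(z^\circ)=0$. Extend $Y$ to a local vector field that fixes $z_0$ and $z_m$. The flow of $\chi Y$, for a short time, proves the claim, since the other $\sigma_i$ stay below some $-\delta^\circ$ on the support of $\chi$.

If there is no such $Y$, then by convex separation there are $\lambda_i\ge0$, not all zero, such that $\lambda_i\sigma_i(z^\circ)=0$ and $\sum\lambda_i\,d\sigma_i=0$ on variations of the interior vertices. This relation says that $\lambda_i$ times the final velocity of the $i$-th arc equals $\lambda_{i+1}$ times the initial velocity of the next one. Hence all $\lambda_i$ are positive, the relation is unique up to a factor, and the arcs form a null geodesic $\gamma$ of duration $L$. The function $G=\sum\lambda_i\sigma_i$ is the energy of the broken geodesic whose $i$-th arc takes time $1/\lambda_i$. With the endpoints fixed, $z^\circ$ is a critical point of $G$, with Hessian $2I|_{\J_0}$.

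By the uniqueness of the relation, the map
\[
\Pi(z)=\big(z_0,\ z_m,\ (\lambda_i\sigma_i-\lambda_{i+1}\sigma_{i+1})_{1\le i<m}\big)
\]
is a submersion at $z^\circ$. The kernel of its differential consists of the interior variations annihilated by every $d\sigma_i$, so it is $\J^\perp$. By Lemma~\ref{lem:null} it contains a subspace $\mathcal N$, with $\dim\mathcal N>\dim P$, on which $I$ is negative definite. Use coordinates in which $\Pi$ is linear. For $z$ near $z^\circ$ and small $a\in\mathcal N$, translation by $a$ changes all the functions $\lambda_i\sigma_i$ by the same amount, namely
\[
\tfrac1m\big(G(z+a)-G(z)\big)\le\langle b(z),a\rangle-\kappa|a|^2.
\]
Here $\kappa>0$ is a constant and $b(z)\in\mathcal N$ is continuous.

Since $\dim\mathcal N>\dim P$, the map $(\chi b)\circ z:P\to\mathcal N$ is uniformly $\varepsilon'$-close to a nowhere vanishing map $\tilde b$, for any $\varepsilon'>0$. Translate $z$ by $-s\chi(z)\tilde b/|\tilde b|$, where $s$ runs from $0$ to a small fixed multiple of $r$. Each $\lambda_i\sigma_i$ increases by at most $s\varepsilon'-\kappa s^2\chi(z)^2$. For small $\varepsilon'$ this proves the claim.

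\smallskip
Choose neighborhoods $U_1,\dots,U_l$ as in the claim, with relatively compact open subsets $U_j'\subset U_j$ that cover $\mathcal C$. Take $r$ so small that a displacement by $lr$ cannot move a point of $U_j'$ out of $U_j$. Let $\delta$ and $\delta^\circ$ be the least of the corresponding constants. Choose $\eta$ so that moving the last vertex of a chain in $\mathcal C$ by at most $\eta$ gives a chain in $\bigcup U'_j$ with $F<\delta/2$.

Now take the chains inscribed in the final arcs of $c$, replace their last vertices by $e(p)$, and apply the $l$ deformations in turn, with $l\varepsilon<\frac12\min\{\delta,\delta^\circ\}$. At the end $F<0$ on all of $P$, and the resulting broken geodesics are the new final arcs. The statement on the homotopy class follows from the construction.

Over the compact set $P_0$ the initial value of $F$ is negative, so for small $\varepsilon$ it stays negative during all the deformations. Finally, a timelike arc in a convex neighborhood is joined to its chord by a timelike homotopy, in which a growing initial subarc is replaced by its chord.
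\end{proof}

By repeating the lemma, one can move the endpoints of a timelike family along any given homotopy. The duration that is required, and the duration that is lost, are bounded by a constant that depends on the homotopy but not on the family.

\subsection{Existence of clocks}

\begin{prop}\label{prop:clock}
Either the universal covering $\widetilde M$ has a compact Cauchy hypersurface, or $g$ has a contractible clock.
\end{prop}

\begin{proof}
Suppose that some $x\in\widetilde M$ lies on no closed timelike curve. We argue as in Penrose's singularity theorem; for the causality theory see \cite[Chapter~8]{Wa}. An achronal null geodesic has no conjugate pair in its interior, so by Lemma~\ref{lem:null} the lengths of such geodesics are uniformly bounded. The set $S=\partial I^+(x)$ is nonempty, closed, achronal and edgeless. Each of its points other than $x$ lies on a null geodesic in $S$ that either starts at $x$ or is past inextendible. The length bound excludes the second possibility and shows that $S$ is compact. The Cauchy horizons of $S$ are generated by achronal null geodesics that are inextendible in one direction, so they are empty. Thus $S$ is a Cauchy hypersurface.

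We may therefore assume that every point of $M$ lies on a contractible timelike loop. Moving these loops by diffeomorphisms close to the identity, we find closed balls $U_1,\dots,U_r$ whose interiors cover $M$, and timelike families of loops $c^j_x$ based at $x\in U_j$, each family being contractible through based loops.

We claim that there is $B>0$ with the following property. Let $\alpha$ be a timelike family over $U_j$ such that $\alpha_x$ ends at $x$ and has duration at least $B$. Then, for every $k$, there is a timelike homotopy from $\alpha$ to the concatenation $\alpha*(c^j)^k$, during which no duration falls more than $B$ below its initial value.

To see this, consider the family $\alpha_x*c^j_x|_{[0,s]}$ over $U_j\times[0,1]$. Its endpoints are the points $c^j_x(s)$. Move them to $x$ along the contraction of $c^j$, using Lemma~\ref{lem:move}. They do not move when $s=0$ or $s=1$. We thus obtain a timelike homotopy $H$ from $\alpha$ to $\alpha*c^j$, and both the duration required and the duration lost are bounded by a constant $B$ independent of $\alpha$. Performing $H$, $H*c^j,\dots,H*(c^j)^{k-1}$ in succession proves the claim.

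Choose functions $\chi_j:M\to[0,1]$, supported in the interiors of the $U_j$, such that the sets $\{\chi_j=1\}$ cover $M$. Put $T=(r+1)B$, and start with the family of flow lines from $\varphi_{-T}(x)$ to $x$, for $x\in M$. For $j=1,\dots,r$ in turn, apply the homotopy of the claim to the current family, and stop it at time $\chi_j(x)$. All durations remain at least $B$. In the final family they are at least $k\tau_0-rB$, where $\tau_0>0$ is the least duration of a loop $c_x^j$.

Since $T$ does not depend on $k$, for large $k$ Lemma~\ref{lem:move} allows us to move the endpoint $x$ back to $\varphi_{-T}(x)$ along the flow. After renaming the base points, we have a timelike family of loops $c:M\times(\R/\Z)\to M$ with $c(x,0)=x$, homotopic to the projection.

It remains to smooth $c$. Embed $M$ in a Euclidean space, with nearest point retraction $\pi$. Mollify $c$ in $t$ and average over nearby $x$ with a fine partition of unity. This gives a smooth map $\bar c$, uniformly close to $c$, whose $t$-derivative is an average of velocities of $c$ at nearby points. These velocities lie in a compact set of future timelike vectors, and the cones are convex. Hence $\Phi(x,t)=\pi\big(\bar c(x,t)+x-\bar c(x,0)\big)$ is a contractible clock.
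\end{proof}

\section{Cycles in the spaces of polygons}\label{sec:cycles}

We return to arbitrary index $q$. Joining consecutive vertices by minimal $h$-geodesics defines a map $\iota:D_N\to\Lambda M$. Fix a component $\Lambda$ of $\Lambda M$. From now on $D_N$ stands for $\iota^{-1}(\Lambda)$.

\begin{prop}\label{prop:cycles}
Let $g$ be admissible, let $\rho$ be small, and let $\mathcal V\subset H_k(\Lambda,\Lambda\cap M)$ be a finite dimensional subspace. There are constants $0<\varepsilon<A$ such that, for all large $N$, one has an open set $O\subset D_N$, a compact pair $(\Sigma,\Sigma_0)$ in $D_N$, and a homomorphism
\[
J:H_{k+qN}(D_N,O)\longrightarrow H_k(\Lambda,\Lambda\cap M)
\]
with the following properties:
\begin{enumerate}
\item $\{E<2\varepsilon\}\subset O$;
\item $E<A$ and $Q<A$ on $\Sigma$, and $E<0$ on $\Sigma_0$;
\item the image of $H_{k+qN}(\Sigma,\Sigma_0)$ under $J$ contains $\mathcal V$.
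\end{enumerate}
The same data serve for all metrics in a $C^\infty$ neighborhood of $g$ that does not depend on $N$.
\end{prop}

\begin{proof}
Regard the clock $\Phi$ as a periodic map on $M\times\R^q$. The image of $\partial_t\Phi(x,0)$ is a maximal negative subspace of $T_xM$. Let $\theta:TM\to\R^q$ be the $g$-orthogonal projection onto this subspace, followed by the inverse of $\partial_t\Phi(x,0)$. Then $g$ is positive definite on $\ker\theta$. Consequently the matrices $T(x,t)=\theta\circ\partial_t\Phi(x,t)$ are invertible, with uniformly bounded inverses, and $T(x,0)$ is the identity.

\smallskip
\emph{The homomorphism.} For $z\in D_N$ write $z_{i+1}=\exp^h_{z_i}v_i$, and put
\[
\Theta(z)=(\theta(v_i))_i\in\R^{qN},\qquad Z=\Theta^{-1}(0).
\]
By \eqref{eq:sigma}, $E\ge\kappa Q$ on $Z$ for some $\kappa>0$. Let $\Lambda^0\subset\Lambda$ consist of the loops that stay at distance less than $\rho$ from their base point. It deformation retracts onto $\Lambda\cap M$, and $W=\iota^{-1}(\Lambda^0)$ contains $\{Q<\rho^2\}$. Thus (1) holds with $O=(D_N\setminus Z)\cup W$ and $2\varepsilon=\kappa\rho^2$.

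Let $\xi\in H^{qN}(D_N,D_N\setminus Z)$ be the pullback by $\Theta$ of the generator of $H^{qN}(\R^{qN},\R^{qN}\setminus\{0\})$. We define $J$ as the cap product with $\xi$, which takes values in $H_k(D_N,W)$, followed by $\iota_*$.

\smallskip
\emph{The cycles.} There is a continuous family of \emph{uniformly} Lipschitz paths $\zeta(y,\tau)$ from $\Phi(y,\tau)$ to $y$, for $(y,\tau)\in M\times\R^q$. If $\Phi$ is contractible, take the tracks of a smooth homotopy. If $\pi_1(M)$ is finite, we use the theorem of Calder and Siegel \cite{CS}: homotopic maps from a finite dimensional normal space to a closed manifold with finite fundamental group are joined by a homotopy with equicontinuous tracks. Apply it to $\Phi$ and the projection $M\times\R^q\to M$, and replace the tracks by inscribed broken $h$-geodesics.

The constant loops are a retract of their component, so $H_k(\Lambda)\to H_k(\Lambda,\Lambda\cap M)$ is onto. Choose a finite complex $P$ and a continuous family of uniformly Lipschitz loops $\alpha_p\in\Lambda$, $p\in P$, such that the image of $H_k(P)$ contains $\mathcal V$. With $y=\alpha_p(0)$, define
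\[
x_{p,\tau}=\zeta(y,\tau)*\zeta(y,0)^{-1}*\alpha_p:[0,1]\longrightarrow M.
\]
This is a path from $\Phi(y,\tau)$ to $y$, with a Lipschitz constant independent of $p$ and $\tau$. The family of loops $x_{p,0}$ is homotopic to $\alpha_p$.

For a sequence $u=(u_0,\dots,u_{N-1})$ of vectors put $\|u\|^2=N\sum|u_i|^2$. Let $B\subset(\R^q)^N$ be the ball $\|u\|\le R$, with $R$ to be chosen. For $u\in B$ let $t_i=u_0+\dots+u_{i-1}$ and $\tau=t_N$, and set
\[
x_i=x_{p,\tau}(i/N),\qquad z_i=\Phi(x_i,t_i),\qquad 0\le i\le N.
\]
Then $z_0=\Phi(y,\tau)=z_N$. Since $|u_i|\le R/\sqrt N$, for large $N$ this defines a map $\Psi:P\times B\to D_N$. The sides of the polygon $\Psi(p,u)$ are
\[
v_i=\partial_t\Phi(x_i,t_i)\,u_i+r_i,\qquad |r_i|\le C\big(N^{-1}+|u_i|^2\big).
\]
Hence $\|r\|\le C_1$ as soon as $N\ge R^4$, where $C_1$ does not depend on $R$. By \eqref{eq:sigma} and the definition of a clock, there are $C_2,\kappa'>0$, also independent of $R$, such that for large $N$
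\[
E(\Psi(p,u))\le C_2-\kappa'\|u\|^2,\qquad Q(\Psi(p,u))\le C_2(1+R^2).
\]
For large $R$ and a suitable $A$, this gives (2) with $\Sigma=\Psi(P\times B)$ and $\Sigma_0=\Psi(P\times\partial B)$.

Finally, $\Theta(\Psi(p,u))=\big(T(x_i,t_i)u_i+\theta(r_i)\big)_i$. If $R$ is large, then on $P\times\partial B$ the first term has larger norm than the second. We can therefore deform the second term to zero, and then pass through the maps $\big(T(x_i,st_i)u_i\big)_i$ with $s$ going from $1$ to $0$, without meeting the origin on $P\times\partial B$. The final map is $(p,u)\mapsto u$. So $\Psi^*\xi$ is the pullback of the generator of $H^{qN}(B,\partial B)$. By naturality of the cap product, for $a\in H_k(P)$ the class $J\Psi_*(a\times[B])$ is, up to sign, the image of $a$ under $\iota\circ\Psi(\cdot,0)$. This map is homotopic to $p\mapsto\alpha_p$, which proves (3).

The objects $\theta$, $\Psi$ and $J$ can be kept fixed when $g$ is perturbed, and the estimates for $E$ are locally uniform in $g$.
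\end{proof}

\section{On the Morse inequalities}\label{sec:morse}

For a component $\Lambda$ of $\Lambda M$, let $\mathcal G_k(\Lambda)$ be the set of spacelike periodic geodesics $\gamma\in\Lambda$ with
\[
\mu(\gamma)\le k+q\le\mu(\gamma)+\nu(\gamma).
\]
By \eqref{eq:hess}, this condition says that at the corresponding critical points of $E$ the degree $d=k+qN$ lies between the index and the index plus the nullity.

\begin{defin}
The metric $g$ \emph{satisfies the Morse inequalities} if
\begin{equation}\label{eq:morse}
\dim H_k(\Lambda,\Lambda\cap M)\le\sum_{\gamma\in\mathcal G_k(\Lambda)}\beta(\gamma)
\end{equation}
for every field $\K$, and for all $\Lambda$ and $k$ such that $\mathcal G_k(\Lambda)$ is a finite, possibly empty, set of isolated geodesics.
\end{defin}

\subsection{The Lorentzian case}

\begin{lem}\label{lem:bound}
Let $g$ be Lorentzian and satisfy {\rm(N)}. There is $t_0>0$ such that for all $A$ and $j$ there is $K_0$ with the following property. If $\gamma$ is a periodic geodesic of $g_t=g+th$, where $0\le t\le t_0$, and if $|g_t(\dot\gamma,\dot\gamma)|\le A$ and $\mu(\gamma)\le j$, then $|\dot\gamma|^2\le K_0$.
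\end{lem}

\begin{proof}
By Lemma~\ref{lem:null}, null geodesic segments of some length $L$ have $\mu_0\ge2$. By semicontinuity and compactness there is $t_0>0$ such that, for $0\le t\le t_0$, the metric $g_t$ is Lorentzian and $\mu_0\ge2$ for every $g_t$-geodesic segment of length $L$ whose initial velocity $v$ satisfies $|g_t(v,v)|\le t_0|v|^2$.

Cut $\gamma$ into $r$ segments of length $L$ and one of length at most $L$. Call one of the first $r$ segments \emph{slow} if its initial speed is less than $\sqrt{A/t_0}$. Those that are not slow have $\mu_0\ge2$. By \eqref{eq:speed}, which holds uniformly in $t$, a slow segment takes time at least $Le^{-CL}\sqrt{t_0/A}$. The period is $1$, so the number of slow segments is bounded by some $r_0=r_0(A)$.

A segment of length at most $L$ can be divided into a bounded number of short arcs, and so has $\mu_0\ge-C_1$ for a constant $C_1>0$. Lemma~\ref{lem:index}(2) now gives
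\[
j\ge\mu(\gamma)\ge2(r-r_0)-C_1(r_0+1)-r.
\]
This bounds $r$, hence the length of $\gamma$. The minimum of $|\dot\gamma|$ is at most the length, and \eqref{eq:speed} then bounds the maximum.
\end{proof}

\begin{teo}\label{thm:main}
Let $(M,g)$ be a closed time orientable Lorentzian manifold that satisfies {\rm(N)}. Then either its universal covering has a compact Cauchy hypersurface, or $g$ satisfies the Morse inequalities.
\end{teo}

\begin{proof}
By Proposition~\ref{prop:clock} we may assume that $g$ is admissible. Suppose that $\mathcal G_k(\Lambda)$ is a finite set of isolated geodesics. Let $\mathcal V\subset H_k(\Lambda,\Lambda\cap M)$ be finite dimensional, and take the data of Proposition~\ref{prop:cycles}. Let $t_0$ and $K_0$ be given by Lemma~\ref{lem:bound} for the bounds $12A$ and $k+2$. Fix a number $K$ larger than $A$, $2K_0$, $4A/t_0$, and $\int|\dot\gamma|^2$ for every $\gamma\in\mathcal G_k(\Lambda)$.

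Let $w_0$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $-2\le w_0'\le0$. For large $N$ we shall apply Lemma~\ref{lem:cutoff} with
\[
f=E,\qquad w=w_0(Q/K),\qquad\lambda=A,\qquad d=k+N,
\]
and with a regular value $a\in(\varepsilon,2\varepsilon)$ of $E$. In the notation of that lemma, $\Sigma\subset Y_\lambda$ and $\Sigma_0\subset Y_0\subset O$. By Proposition~\ref{prop:cycles}(3), the image of $H_d(Y_\lambda,Y_0)$ in $H_d(D_N,Y_0)$ therefore has dimension at least $\dim\mathcal V$. It suffices to show that, for large $N$, every relevant point lies on a circle $\Gamma_N(\gamma)$ with $\gamma\in\mathcal G_k(\Lambda)$.

A relevant point $z$ is a critical point of $E-\lambda'w$ at level $a$, for some $\lambda'\in[0,2A]$. Since $a$ is regular, $Q(z)\le2K$. Hence $z$ is a critical point of $E+tQ$ for the constant
\[
t=-\frac{\lambda'}K\,w_0'\Big(\frac{Q(z)}K\Big)\in\Big[0,\frac{4A}K\Big],
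\]
and $0\le E(z)+tQ(z)\le12A$. The Hessians of $E-\lambda'w$ and $E+tQ$ at $z$ differ by a form of rank at most one. So the index of $E+tQ$ at $z$ is at most $d+1=(N-1)+k+2$.

Suppose that for arbitrarily large $N$ there is a relevant point with $Q\ge K/2$. Lemma~\ref{lem:limit} then gives a periodic geodesic $\gamma$ of some $g_t$, $0\le t\le t_0$, such that
\[
|g_t(\dot\gamma,\dot\gamma)|\le12A,\qquad\mu(\gamma)\le k+2,\qquad\int|\dot\gamma|^2\ge K/2>K_0.
\]
This contradicts Lemma~\ref{lem:bound}. Thus for large $N$ all relevant points lie in $\{Q<K/2\}$, where $w=1$. They are critical points of $E$ at positive levels, and by \eqref{eq:hess} they come from $\mathcal G_k(\Lambda)$. Lemma~\ref{lem:cutoff} yields $\dim\mathcal V\le\sum\beta(\gamma)$. Since $\mathcal V$ was arbitrary, \eqref{eq:morse} follows.
\end{proof}

\subsection{Monotone families in arbitrary signature}

\begin{teo}\label{thm:ae}
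Let $g_s$ be a smooth family of admissible metrics of index $q$, with $s$ in an open interval, such that $\partial_sg_s$ is positive definite. Then $g_s$ satisfies the Morse inequalities for almost every $s$.
\end{teo}

\begin{proof}
It is enough to consider prime fields. There are countably many pairs $(\Lambda,k)$, and each homology group has countable dimension. We may therefore fix $\K$, $\Lambda$, $k$ and a finite dimensional $\mathcal V$, and work on a small compact interval of parameters on which the data of Proposition~\ref{prop:cycles} are common to all $g_s$. Write $E_s$ for the function $E$ of $g_s$. The expansion \eqref{eq:sigma} can be differentiated in $s$, so for small $\rho$ there is $\kappa>0$, independent of $N$, with
\begin{equation}\label{eq:mono}
E_{s+\delta}\ge E_s+\kappa\delta Q\qquad(\delta\ge0).
\end{equation}

Put $d=k+qN$. For $c>\varepsilon$ and $1\le j\le\dim\mathcal V$ define
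\begin{gather*}
\mathcal V(s,c)=\mathcal V\cap J\big(H_d(\{E_s<c\},\{E_s<\varepsilon\})\big),\\
c_{j,N}(s)=\inf\{c:\dim\mathcal V(s,c)\ge j\}.
\end{gather*}
By Proposition~\ref{prop:cycles} and \eqref{eq:mono}, the functions $c_{j,N}$ are nondecreasing and take values in $[2\varepsilon,A]$. By Fatou's lemma, for almost every $s$ they are all differentiable at $s$ and $\liminf_N\sum_jc_{j,N}'(s)<\infty$.

Fix such an $s$, and assume that the set $\mathcal G_k(\Lambda)$ of $g_s$ is finite and consists of isolated geodesics. There is $K>0$ such that $c'_{j,N}(s)<K$ for all $j$, for infinitely many $N$. Fix a large $N$ of this kind. Choose a compactly supported $w\ge0$ that equals $1$ on $\{Q\le(K+1)/\kappa\}$ and near the circles $\Gamma_N(\gamma)$, $\gamma\in\mathcal G_k(\Lambda)$.

Let $c$ be a value taken by exactly $m\ge1$ of the numbers $c_{j,N}(s)$. Since cycles have compact support, $\dim\mathcal V(s,c)$ is the number of $j$ with $c_{j,N}(s)<c$. For small $\delta>0$ we therefore have
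\[
\dim\mathcal V(s+\delta,c+K\delta)\ge\dim\mathcal V(s,c)+m.
\]
Choose $m$ relative cycles of $(\{E_{s+\delta}<c+K\delta\},\{E_{s+\delta}<\varepsilon\})$ whose images under $J$ lie in $\mathcal V$ and are independent modulo $\mathcal V(s,c)$. By the exact sequence of a triple, these cycles are independent in $H_d(D_N,\{E_s<c\})$.

Apply Lemma~\ref{lem:cutoff} with $f=E_s$, a regular value $a\in(c-\delta,c)$, and $\lambda=(K+1)\delta$. At a point of one of our cycles where $E_s>a$, inequality \eqref{eq:mono} gives $\kappa Q<K+1$, so that $w=1$. Hence the cycles lie in $(Y_\lambda,Y_0)$, and they are independent in $H_d(D_N,Y_0)$.

As $\delta\to0$, relevant points can accumulate only at critical points of $E_s$ at level $c$ for which $d$ lies between the index and the index plus the nullity. These belong to our circles, which are isolated and near which $w=1$. So for small $\delta$ the hypothesis of Lemma~\ref{lem:cutoff} holds, and $m$ is at most the sum of $\beta(\gamma)$ over the $\gamma\in\mathcal G_k(\Lambda)$ of energy $c$. Summing over $c$ gives $\dim\mathcal V\le\sum\beta(\gamma)$.
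\end{proof}

\section{Existence and multiplicity of periodic geodesics}\label{sec:appl}

\begin{prop}\label{prop:appl}
If $g$ satisfies the Morse inequalities, then the following hold.
\begin{enumerate}
\item There is a spacelike periodic geodesic, and there is one in each nontrivial free homotopy class.
\item If all spacelike periodic geodesics are nondegenerate, then at least $\dim H_k(\Lambda M,M)$ of them have $\mu\in\{k+q-1,k+q\}$.
\item If $\limsup_k\dim H_k(\Lambda M)=\infty$ for some field, then there are infinitely many geometrically distinct spacelike periodic geodesics.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:morse}, $\mathcal G_k(\Lambda)$ is nonempty whenever $H_k(\Lambda,\Lambda\cap M)\ne0$. For a nontrivial class take $k=0$. If $M$ is simply connected, its first nonzero homotopy group $\pi_{k+1}(M)$ is isomorphic to $H_k(\Lambda M,M;\Z)$, and so $H_k(\Lambda M,M)\ne0$ for some field. This proves (1). Statement (2) follows from \eqref{eq:morse} and Lemma~\ref{lem:beta}.

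If the conclusion of (3) fails, every spacelike periodic geodesic is an iterate of one of finitely many $\gamma_1,\dots,\gamma_r$. Only finitely many then have energy below a given bound, so all are isolated. By Lemma~\ref{lem:index}(3), an iterate $\gamma_i^m$ can belong to a set $\mathcal G_k(\Lambda)$ only if $|m\alpha_i-k|$ is less than a fixed constant. For large $k$ there is no such $m$ if $\alpha_i\le0$, and the number of such $m$ is bounded if $\alpha_i>0$. Lemma~\ref{lem:beta} and \eqref{eq:morse} then bound $\dim H_k(\Lambda M)$ uniformly for large $k$.
\end{proof}

\begin{cor}\label{cor:exist}
Let $(M,g)$ be a closed Lorentzian manifold in which every inextendible null geodesic has a pair of conjugate points.
\begin{enumerate}
\item There is a periodic geodesic that is not null.
\item If $g$ is time orientable and $\pi_1(M)$ is not virtually $\Z$, then all conclusions of Proposition~\ref{prop:appl} hold.
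\item If $\pi_1(M)$ is finite and the universal covering is not a rational homology sphere, then there are infinitely many geometrically distinct spacelike periodic geodesics.
\end{enumerate}
\end{cor}

\begin{proof}
Condition (N) lifts to finite coverings, so in (1) we may assume that $g$ is time orientable. Suppose that the universal covering has a compact Cauchy hypersurface. Then it has two ends, and so $\pi_1(M)$ is virtually $\Z$. In this case (1) is Tipler's theorem \cite{Ti}: a compact spacetime having a regular covering with a compact Cauchy hypersurface contains a timelike periodic geodesic. In every other case Theorem~\ref{thm:main} and Proposition~\ref{prop:appl} apply. This proves (1) and (2).

For (3), pass to the universal covering. Its Euler characteristic vanishes, so its rational cohomology ring can be generated by one element only if it is that of an odd dimensional sphere. When at least two generators are needed, the rational Betti numbers of the free loop space are unbounded, by the theorem of Vigu\'e-Poirrier and Sullivan \cite{VS}.
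\end{proof}

Recall that the \emph{null generic condition} requires the curvature operator on $\dot\gamma^\perp/\R\dot\gamma$ to be nonzero somewhere along each inextendible null geodesic $\gamma$. It holds if $\mathrm{Ric}(v,v)>0$ for all null vectors $v$.

\begin{cor}
Let $(M,g)$ be a closed, null geodesically complete Lorentzian manifold of dimension at least three. Assume that $\mathrm{Ric}(v,v)\ge0$ for null vectors $v$, and that the null generic condition holds. Then the conclusions of Corollary~\ref{cor:exist} hold for $g$ and for every metric conformal to $g$.
\end{cor}

\begin{proof}
These hypotheses imply (N) by \cite[Proposition~4.4.5]{HE}. Null geodesics, up to parametrization, and their conjugate points are conformally invariant.
\end{proof}

\begin{example}\label{ex:contact}
Let $\theta$ be a contact form on a closed manifold $M$. Let $h_0$ be any Euclidean structure on $\ker\theta$, extended by zero on the Reeb field, and put $g_\lambda=\lambda h_0-\lambda^2\theta^2$. As $\lambda\to\infty$, the structure functions of the natural orthonormal frames approach those of a Heisenberg algebra. Around any point, $g_\lambda$ thus converges smoothly to a left invariant metric on the Heisenberg group with timelike center, and the convergence is uniform in the point. The limit metric has positive definite Ricci tensor, and its geodesics have constant speed for a left invariant Riemannian metric. Its null geodesics therefore have conjugate points within a bounded length. By the semicontinuity of $\mu_0$, the metric $g_\lambda$ satisfies (N) for large $\lambda$, and so do all metrics near it.

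Hence Theorem~\ref{thm:main} applies to a nonempty open set of metrics on every closed orientable three-manifold. Corollary~\ref{cor:exist}(3) applies, for instance, to such a set on $S^2\times S^3$.
\end{example}

\begin{example}
A locally free action of a $q$-dimensional torus with negative definite orbits is a clock, whether or not it preserves the metric. If $\pi_1(M)$ is finite, Theorem~\ref{thm:ae} then shows that Proposition~\ref{prop:appl} applies to $g+sh$ for almost every small $s$. This includes Lorentzian metrics with a timelike conformal Killing field, which admit a timelike circle action \cite{Sa}, as well as all metrics with wider cones.
\end{example}

\begin{rem}
We do not know whether the exceptional set in Theorem~\ref{thm:ae} can be nonempty. On simply connected rational homology spheres our arguments give existence and the Morse inequalities, but in general not infinitely many periodic geodesics.
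\end{rem}

\appendix
\section{Two finite dimensional lemmas}

Let $f$ and $w\ge0$ be smooth functions on a manifold $D$, with $w$ compactly supported. Fix a regular value $a$ of $f$, a number $\lambda>0$ and an integer $d$, and write $Y_{\lambda'}=\{f\le a+\lambda'w\}$. Call a point \emph{relevant} if, for some $\lambda'\in[0,2\lambda]$, it is a critical point of $f-\lambda'w$ at level $a$ at which
\[
\text{index}\le d\le\text{index}+\text{nullity}.
\]

\begin{lem}\label{lem:cutoff}
Suppose that all relevant points lie on finitely many isolated critical circles $\Gamma_i$ of $f$, near which $w=1$. Then the image of $H_d(Y_\lambda,Y_0)$ in $H_d(D,Y_0)$ has dimension at most $\sum\dim C_d(\Gamma_i)$, the sum being taken over the circles with $a<f(\Gamma_i)<a+2\lambda$.
\end{lem}

\begin{proof}
On $\{w>0\}$ put $\phi=(f-a)/w$. The critical points of $\phi$ at level $\lambda'$ are those of $f-\lambda'w$ at level $a$, and the two Hessians differ by a positive factor. Since $a$ is regular and $dw=0$ where $w=0$, the critical points with $0\le\phi\le2\lambda$ form a compact subset of $\{w>0,\ \phi>0\}$. Choose a regular value $\lambda_1\in(\lambda,2\lambda)$ of $\phi$.

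The critical points with $0<\phi<\lambda_1$ that are not on the circles form a compact set, and none of them is relevant. A $C^2$-small perturbation of $\phi$ near this set replaces them by finitely many nondegenerate critical points of index different from $d$. It changes neither $Y_0$ nor $Y_{\lambda_1}$.

The sets $Y_{\lambda'}$ all agree outside the compact support of $w$. On an interval free of critical values their boundaries form a smooth family of hypersurfaces, so these sets are related by a compactly supported isotopy. The usual subadditivity of Betti numbers gives $\dim H_d(Y_{\lambda_1},Y_0)\le\sum\dim C_d(\Gamma_i)$. The map in the statement factors through this group.
\end{proof}

\begin{lem}\label{lem:limit}
Assume that $g_t=g+th$ is nondegenerate for $0\le t\le t_0$. For a sequence $N\to\infty$, let $z^N\in D_N$ be a critical point of $E+t_NQ$, of index $i_N$, where $t_N\in[0,t_0]$ and $Q(z^N)$ is bounded away from $0$ and $\infty$. Then, along a subsequence, $t_N\to t$ and there is a periodic geodesic $\gamma$ of $g_t$ with
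\[
Q(z^N)\to\int|\dot\gamma|^2,\qquad (E+t_NQ)(z^N)\to g_t(\dot\gamma,\dot\gamma),
\]
and $\mu(\gamma)\le\liminf\big(i_N-q(N-1)\big)$.
\end{lem}

\begin{proof}
Put $\sigma^t=\sigma+t\dist^2$ and $\tau=1/N$. Criticality means that, for $t=t_N$, the two expressions
\[
p_i=-N\partial_1\sigma^t(z_i,z_{i+1})=N\partial_2\sigma^t(z_{i-1},z_i)
\]
agree. The sides of $z^N$ have length at most $\sqrt{Q/N}$. For large $N$, therefore, $|p_i|$ is comparable to $N\dist(z_i,z_{i+1})$, and
\[
\big||p_{i+1}|-|p_i|\big|\le CN\dist(z_i,z_{i+1})^2.
\]
Summing, we get $\max|p_i|\le C'(\sqrt Q+Q)$.

In a chart, $\sigma^t(x,x+\tau v)=\tau^2\mathcal L(x,v,\tau,t)$, where $\mathcal L$ is smooth and equals $g_t(v,v)$ at $\tau=0$. The passage from $(z_i,p_i)$ to $(z_{i+1},p_{i+1})$ is given by
\[
p_i=\mathcal L_v-\tau\mathcal L_x,\qquad z_{i+1}=z_i+\tau v,\qquad p_{i+1}=\mathcal L_v.
\]
By the implicit function theorem, on bounded sets this is a smooth map of the form $\mathrm{id}+\tau\mathcal X_t+O(\tau^2)$, in the $C^1$ sense, where $\mathcal X_t$ is the geodesic vector field of $g_t$. Its iterates converge in $C^1$ to the geodesic flow along bounded orbits. A subsequence of $z^N$ therefore converges, together with its difference quotients, to a periodic geodesic $\gamma$ of $g_t$. This gives the two limits.

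Now fix a large integer $m$, and consider the variations of $z^N$ that vanish at the $m$ vertices $z_{jN/m}$. On each of the $m$ intervening arcs use a chart, and let $G_j$ be the matrix of $g_t$ at $\gamma(j/m)$. By the discrete Poincar\'e inequality, the Hessian on the $j$-th arc differs from $2N\sum G_j(V_{i+1}-V_i,V_{i+1}-V_i)$ by at most $\big(C/m+o(1)\big)N\sum|V_{i+1}-V_i|^2$. Thus, for large $m$ and $N$, the Hessian is nondegenerate on these variations and has index $q(N-m)$ there.

The orthogonal complement of this subspace consists of the variations that solve the linearized recursion on each arc. They are determined by their values at the $m$ vertices, and on them the Hessian is the sum of the pairings of these values with the jumps of the linearized momentum. By the $C^1$ convergence above, this form tends to $2I|_\J$, where $\J$ is defined by the subdivision of $\gamma$ into $m$ arcs. Hence, for large $N$,
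\[
i_N\ge q(N-m)+\nm(I|_\J)=q(N-1)+\mu(\gamma).\qedhere
\]
\end{proof}

\end{document}
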